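\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\AutCR}{\operatorname{Aut}_{\rm CR}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Automorphism groups of smooth compact CR manifolds]
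{Automorphism groups of smooth compact CR submanifolds of Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V05, 32V25, 32V40, 32H40, 32M05}
\keywords{CR automorphism group, Lie group structure, boundary regularity,
infinite type}

\begin{abstract}
We prove that the CR automorphisms of a smooth compact minimal CR
submanifold of a Stein manifold form a Lie group in the topology of uniform
convergence, and that CR automorphisms of class $\cC^1$ are smooth. The
codimension is arbitrary, and nothing is assumed about the Levi form or the
type. The same holds for every smooth compact hypersurface in complex
dimension at least two. For every bounded domain with smooth boundary,
pseudoconvex or not, the identity component of the automorphism group acts
smoothly on the closure.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Myers and Steenrod \cite{MS}, the isometries of a
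Riemannian manifold are smooth and form a Lie group in the compact-open
topology. H.~Cartan \cite{Ca} showed that the automorphisms of a bounded
domain in $\C^N$ form a Lie group as well. The first result reflects the
local rigidity of a metric. The second comes from boundedness alone, since
a complex structure has no local rigidity.

Lamel, Mir and Zaitsev \cite{LMZ} looked for a CR counterpart of Cartan's
theorem, and obtained one for compact real-analytic hypersurfaces in Stein
manifolds. Their proof goes through local rigidity: compactness and
analyticity together force a nondegeneracy condition at each point, under
which local automorphisms are parametrized by finite jets. A smooth compact
hypersurface need not satisfy any such condition. This leaves the following
question:

\smallskip
{\em Is the CR automorphism group of a smooth compact CR submanifold of a
Stein manifold a Lie group, even when the CR structure has no local
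rigidity?}
\smallskip

Throughout, smooth means $\cC^\infty$, and $\AutCR(M)$ is the group of
smooth CR diffeomorphisms of $M$ onto itself. For compact $M$ it carries
the $\cC^r$ topologies, $0\le r\le\infty$. For hypersurfaces the answer
requires no hypothesis.

\begin{Cor}\label{c:hyp}
Let $M$ be a smooth compact real hypersurface in a Stein manifold of
dimension at least two. Then $\AutCR(M)$ is a Lie group in the topology of
uniform convergence, and it acts smoothly on $M$. The $\cC^r$ topologies
on it agree for all $0\le r\le\infty$. Every CR automorphism of $M$ of
class $\cC^1$ is smooth.
\end{Cor}

Our main result holds in every codimension. We say that $M$ has the
{\em wedge extension property} if at each point of $M$ there is a wedge to
which all continuous CR functions on $M$ extend holomorphically (see
Section~\ref{s:criterion}). Compact hypersurfaces as above have this
property by the Hartogs--Bochner theorem. So do CR submanifolds that are
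minimal at every point, by Tumanov's theorem \cite{Tu}, and generic
submanifolds of $\C^N$ consisting of a single CR orbit, by the theorem of
Merker and J\"oricke \cite{Me,Jo}.

\begin{Thm}\label{t:main}
Let $M$ be a smooth compact CR submanifold of a Stein manifold, with the
wedge extension property.
\begin{enumerate}
\item[(i)] The $\cC^r$ topologies on $\AutCR(M)$ agree for
$1\le r\le\infty$. In this topology $\AutCR(M)$ is a Lie group acting
smoothly on $M$.
\item[(ii)] If $M$ is minimal at every point, or is a hypersurface in a
Stein manifold of dimension at least two, then this topology is also the
$\cC^0$ topology.
\item[(iii)] Every CR diffeomorphism of class $\cC^1$ from $M$ onto a
smooth CR submanifold of a Stein manifold is smooth.
\end{enumerate}
\end{Thm}

For Levi-nondegenerate hypersurfaces, the Lie group structure comes from
the Cartan connection \cite{Ta,CM}. The equality of the $\cC^0$ and
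$\cC^\infty$ topologies is then a case of a theorem of Frances and Melnick
on parabolic geometries \cite{FM}. For smooth CR manifolds that are
finitely nondegenerate and of finite type at every point, the Lie group
structure is due to Baouendi, Rothschild, Winkelmann and Zaitsev
\cite{BRWZ} and to Kim and Zaitsev \cite{KZ}. The more degenerate
structures treated in \cite{LMZ} and by Juhlin and Lamel \cite{JL} are
real-analytic. The classical local results on smoothness of CR
diffeomorphisms also require nondegeneracy, see \cite{NWY,La}. For
pseudoconvex domains, smooth extension of biholomorphisms under an a priori
H\"older or Lipschitz type hypothesis was studied by Lempert \cite{Le};
see also \cite{Kr}.

A locally compact subgroup of a Hausdorff topological group is closed, so
Theorem~\ref{t:main} has the following consequence.

\begin{Cor}\label{c:min}
Let $M$ be a smooth compact CR submanifold of a Stein manifold, minimal at
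every point. Then all conclusions of Corollary~{\rm\ref{c:hyp}} hold for
$M$. If a sequence in $\AutCR(M)$ converges uniformly to a homeomorphism,
then the limit is in $\AutCR(M)$ and the convergence is in $\cC^\infty$.
\end{Cor}

These corollaries extend Corollaries 1.1 and 1.3 of \cite{LMZ} to the
smooth category. They also sharpen the real-analytic statements. There the
$\cC^r$ topologies were shown to agree for $r\ge k$, with $k$ depending on
$M$, and we see that $k=0$ always works.

The method also applies to automorphisms of domains which are not assumed
to have any boundary regularity.

\begin{Thm}\label{t:domain}
Let $D$ be a relatively compact domain with smooth boundary in a Stein
manifold. Then the action of the identity component $\Aut(D)^0$ of
$\Aut(D)$ extends to a smooth action
$\Aut(D)^0\times\overline D\to\overline D$.
\end{Thm}

Smooth extension of automorphisms is Fefferman's theorem \cite{Fe} for
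strictly pseudoconvex domains. By Bell and Ligocka \cite{BL}, it holds
whenever the Bergman projection preserves smoothness up to the boundary.
That condition can fail \cite{Ba}, even for pseudoconvex domains \cite{Ch}.
Theorem~\ref{t:domain} gives the extension for every connected group of
automorphisms of every smoothly bounded domain. We make no claim about the
other components of $\Aut(D)$.

\begin{Exa}
A smooth compact hypersurface in $\C^2_{z,w}$ may contain an open piece of
the hyperplane $\im w=0$. On this piece $(z,w)\mapsto(z,\theta(w))$ is a
local CR automorphism for every $\cC^1$ diffeomorphism $\theta$ of $\R$.
So Corollary~\ref{c:hyp} has no local version.

No hypothesis of Corollary~\ref{c:min} can be omitted. Every diffeomorphism
of $S^1$ acts on the nonminimal manifold $S^3\times S^1\subset\C^3$. The
manifolds $S^3\times\C\subset\C^3$ and
$S^3\times\mathbb P^1\subset\C^2\times\mathbb P^1$ are minimal, and have
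the automorphisms $(z,w)\mapsto(z,w+q(z))$ for every CR function $q$ on
$S^3$. These form an infinite-dimensional family, and $q=(1-z_1)^{3/2}$
gives one that is $\cC^1$ but not smooth.
\end{Exa}

No jet parametrization is used in the proofs. In
Section~\ref{s:criterion} we reduce the Lie group property to a linear
problem, the smoothness of infinitesimal automorphisms with distribution
coefficients. As in Cartan's proof, these arise as limits of difference
quotients. In Section~\ref{s:reg} we state a regularity theorem which
covers both this problem and $\cC^1$ diffeomorphisms, and we derive the
reflection identities that it needs. It is proved in Section~\ref{s:proof}.
The idea is that the high frequency part of an automorphism must point
along the kernel of the Levi form, which is impossible at a point where its
singularities are extremal with respect to a strictly plurisubharmonic
function. Theorem~\ref{t:main} is deduced in Section~\ref{s:final} and
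Theorem~\ref{t:domain} in Section~\ref{s:domain}.

\section{A sufficient condition for the automorphism group to be a Lie
group}\label{s:criterion}

After embedding the Stein manifold properly, we may assume that
$M\subset\C^N$. We write $Z$ for the coordinates of $\C^N$ and for the
inclusion of $M$. Let $n$ be the rank of $T^{1,0}M$, and let
$\dim M=2n+d$. Given $p\in M$, there is a complex affine map
$\zeta=(z,w)\colon\C^N\to\C^n\times\C^d$ with $\zeta(p)=0$ which sends a
neighbourhood of $p$ in $M$, by a CR diffeomorphism, onto a generic manifold
\[
\im w=\varphi(z,\re w),\qquad \varphi(0)=0,\quad d\varphi(0)=0 .
\]
A {\em wedge at $p$} is a set
\[
\W=\{(z,w): |z|<\eta,\ |\re w|<\eta,\
\im w-\varphi(z,\re w)\in\Gamma_\eta\},
\]
where $\Gamma_\eta$ is the intersection of a nonempty open convex cone
$\Gamma\subsetneq\R^d$ with the ball of radius $\eta$. Its {\em edge} is
the corresponding neighbourhood of $p$ in $M$. Up to an affine change of
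coordinates, $\W$ contains a wedge at each point of its edge.

On any domain, $\delta$ will denote the distance to the boundary. A
holomorphic function $h$ is {\em tempered} if $|h|\le C\delta^{-\lambda}$
for some $C$ and $\lambda$. We use the following standard facts
\cite[Chapter VII]{BER}.
\begin{enumerate}
\item[(B1)] A tempered holomorphic function on $\W$ has a boundary value on
the edge. This is a CR distribution, and it determines the function. We
call it a {\em boundary value from $\W$}.
\item[(B2)] If the boundary value is $\cC^k$, where $0\le k\le\infty$, then
the function is $\cC^k$ up to the edge in every strictly smaller wedge.
\item[(B3)] If a uniformly tempered sequence converges locally uniformly in
$\W$, then the boundary values converge, as distributions, to the boundary
value of the limit.
\end{enumerate}

\begin{Def}
A {\em weak infinitesimal automorphism} of $M$ is a $\C^N$-valued
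distribution $u$ on $M$ which near each point is a boundary value from some
wedge, and which satisfies
\begin{equation}\label{e:tangent}
\re(\partial\rho\cdot u)=0
\end{equation}
for every smooth real function $\rho$ on $\C^N$ vanishing on $M$. Here
$\partial\rho\cdot u=\sum_\mu u_\mu\,\partial\rho/\partial Z_\mu$.
\end{Def}

If such a $u$ is smooth, then $u=VZ$ for a real vector field $V$ on $M$.
For every $(0,1)$ vector field $\bar L$ we have
$[\bar L,V]Z=\bar Lu=0$, so $[\bar L,V]$ is of type $(0,1)$. Hence the flow
of $V$ consists of CR diffeomorphisms.

For the rest of this section $M$ is compact. Let $\CR(M)$ be the Banach
algebra of continuous CR functions on $M$, with the supremum norm. The
wedge extension property means that at each $p$ there is a wedge $\W$ such
that each $h\in\CR(M)$ has a holomorphic extension $\hat h$ to $\W$,
continuous up to the edge. Evaluation of $\hat h$ at a point is then a
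character of $\CR(M)$, so $|\hat h|\le\|h\|$. For $f\in\AutCR(M)$ we write
$\hat f\colon\W\to\C^{n+d}$ for the extension of $\zeta\circ f$. It is
uniformly close to the identity if $f$ is.

\begin{Def}\label{d:E}
Let $r\in\{0,1\}$. We say that $M$ satisfies $(E_r)$ if at each $p\in M$
there are a wedge $\W$ as above, a ball $B\Subset\W$ and a $\cC^r$
neighbourhood $\mathcal N$ of $\id$ in $\AutCR(M)$ such that
$\hat f(B)\subset\W$ and
\begin{equation}\label{e:compat}
\widehat{h\circ f}=\hat h\circ\hat f\quad\text{on }B
\end{equation}
for all $f\in\mathcal N$ and $h\in\CR(M)$.
\end{Def}

\begin{Thm}\label{t:criterion}
Suppose that $M$ satisfies $(E_r)$ and that all its weak infinitesimal
automorphisms are smooth. Then the $\cC^r$ and $\cC^\infty$ topologies on
$\AutCR(M)$ agree, and $\AutCR(M)$ is a Lie group acting smoothly on $M$.
\end{Thm}

The first step bounds the displacement of an automorphism near the edge,
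{\em linearly}, by its displacement on one interior ball. We apply
Bernstein's argument for separately analytic functions (see \cite{Si}) to
an average of the iterates of the automorphism.

\begin{Lem}\label{l:iterate}
Let $\Omega$ be a wedge, or a smoothly bounded relatively compact domain in
a Hermitian manifold, and let $B\Subset\Omega$ be a coordinate ball. There
are constants $C$ and $\lambda$ with the following property. Let $\cH$ be a
Banach space, and let $h\mapsto\hat h\in H^\infty(\Omega)$ and
$U\colon\cH\to\cH$ be linear maps of norm at most one. Suppose that there
is a map $\phi\colon B\to\Omega$ with $|\phi-\id|\le\eps$, in the
coordinates of $B$, such that $\widehat{Uh}=\hat h\circ\phi$ on $B$ for all
$h$. Then
\[
|\widehat{Uh}-\hat h|\le C\eps\|h\|\,\delta^{-\lambda}\quad\text{on }\Omega .
\]
\end{Lem}

\begin{proof}
Assume $\|h\|=1$. Let $2\varrho$ be the radius of $B$, and let $B'$ be the
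concentric ball of radius $\varrho$. We claim that $h_k=(U-1)^kh$ satisfies
\begin{equation}\label{e:diffs}
|\hat h_k|\le(4k\eps/\varrho)^k\quad\text{on }B',\qquad k\ge1 .
\end{equation}
If $2k\eps\ge\varrho$, this follows from $\|U-1\|\le2$. Otherwise, Cauchy's
estimate shows that applying $U-1$ and reducing the radius by $\varrho/k$
multiplies the supremum by at most $2k\eps/\varrho$. Doing this $k$ times
gives \eqref{e:diffs}.

Put $c=\varrho/(24e)$ and
\[
H(t)=\exp\big(ct(U-1)/\eps\big)h,\qquad t\in\C .
\]
For $t\ge0$ we have $\|H(t)\|\le1$, because $\|U\|\le1$. For $|t|\le3$,
\eqref{e:diffs} and $k^k\le e^kk!$ give $|\widehat{H(t)}|\le2$ on $B'$.
Expand the extension of $H(1-\cos\theta)$ as $\sum_{k\ge0}a_k\cos k\theta$.
The $a_k$ are holomorphic on $\Omega$, and $|a_k|\le2$. Since
$|1-\cos\theta|\le3$ for $|\im\theta|\le1$, we also have
$|a_k|\le4e^{-k}$ on $B'$.

A point of $\Omega$ can be joined to $B'$ by a Harnack chain of
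$O(1+|\log\delta|)$ balls. Hadamard's three-circle inequality along the
chain gives $|a_k|\le4\exp(-c_1k\delta^{\lambda_1})$, where
$c_1,\lambda_1>0$ depend only on $\Omega$ and $B$. Differentiating the
expansion twice at $\theta=0$, we obtain
\[
\frac c\eps\,|\widehat{Uh}-\hat h|\le\sum_kk^2|a_k|
\le C\delta^{-3\lambda_1}.\qedhere
\]
\end{proof}

The difference quotients will converge only as distributions, so
\eqref{e:tangent} cannot be obtained by expanding $\rho\circ f=0$. We use
an integral criterion instead. For a smooth form $\Theta$ defined near $M$,
put
\[
D_u\Theta=\frac d{dt}\Big|_{t=0}(Z+tu)^*\Theta\qquad(t\in\R).
\]
This is a linear differential expression in $u$ and $\bar u$, so it makes
sense for a $\C^N$-valued distribution $u$.

\begin{Lem}\label{l:tangent}
Let $M$ be oriented. Suppose that $\int_MD_u(\omega\wedge\bar\beta)=0$ for
all holomorphic forms $\omega$ and $\beta$ on $\C^N$ with polynomial
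coefficients, of degrees $n+d$ and $n$. Then $u$ satisfies
\eqref{e:tangent}.
\end{Lem}

\begin{proof}
By density, $\int_MD_u\Theta=0$ for every smooth $(n+d,n)$-form $\Theta$.
If $\rho$ is real and vanishes on $M$, then
$D_u(\rho\Theta)=2\re(\partial\rho\cdot u)\,\Theta|_M$. Locally
$d\zeta_1\wedge\dots\wedge d\zeta_{n+d}\wedge
d\bar z_1\wedge\dots\wedge d\bar z_n$ has no zeros on $M$, so $\Theta|_M$
can be any smooth form of top degree.
\end{proof}

Assume $(E_r)$. Fix finitely many wedges $\W_\alpha$ whose edges cover $M$,
with balls $B_\alpha$ as in Definition~\ref{d:E}. Restricting the
extensions to these balls gives a bounded linear map
\[
\mathcal R\colon\CR(M)^N\to
\mathcal E=\bigoplus_\alpha\cC^0(\overline B_\alpha,\C^N).
\]
It is injective by the identity theorem.

\begin{Pro}\label{p:quotients}
Let $f_j\in\AutCR(M)\setminus\{\id\}$ tend to $\id$ in $\cC^r$. Put
\[
\eps_j=\|\mathcal R(Z\circ f_j-Z)\|,\qquad u_j=(Z\circ f_j-Z)/\eps_j .
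\]
Along a subsequence, the extensions $\hat u_j$ converge locally uniformly
in each $\W_\alpha$ to the extension of a weak infinitesimal automorphism
$u\ne0$.
\end{Pro}

\begin{proof}
Note that $\eps_j\to0$. Put $g_j=f_j^{-1}$ and
$u_j'=(Z\circ g_j-Z)/\eps_j$. Since $\zeta$ is affine,
$|\hat f_j-\id|\le C\eps_j$ on each $B_\alpha$. Apply
Lemma~\ref{l:iterate}, with $Uh=h\circ f_j$, to the components of $Z$ and
of $Z\circ g_j$. It shows that $\hat u_j$ and $\hat u_j'$ are uniformly
tempered in each $\W_\alpha$. Along a subsequence they converge locally
uniformly to functions $\hat u$ and $\hat u'$. By (B3), $u_j$ converges to
a distribution $u$ on $M$, which on each edge is the boundary value of
$\hat u$. Since $\|\mathcal Ru_j\|=1$, we have $u\ne0$. From
$u_j'\circ f_j=-u_j$ and \eqref{e:compat} we get $\hat u'=-\hat u$.

It remains to prove \eqref{e:tangent}. Suppose first that $M$ is oriented.
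For large $j$ the map $f_j$ is homotopic to the identity, so it preserves
the orientation. With $\omega$ and $\beta$ as in Lemma~\ref{l:tangent}, a
change of variables gives
\begin{equation}\label{e:change}
\int_M\frac{f_j^*\omega-\omega}{\eps_j}\wedge\bar\beta
=\int_M\omega\wedge\frac{\overline{g_j^*\beta-\beta}}{\eps_j}.
\end{equation}
The quotient on the left is the boundary value of the holomorphic form
\begin{equation}\label{e:quot}
\eps_j^{-1}\big((\hat Z+\eps_j\hat u_j)^*\omega-\hat Z^*\omega\big).
\end{equation}
Its coefficients are polynomials in $\eps_j$, $\hat Z$, $\hat u_j$ and the
first derivatives of $\hat Z$ and $\hat u_j$. So these forms are uniformly
tempered, and they converge locally uniformly to the term linear in
$\hat u$. That term has boundary value $D_u\omega$, because $\hat Z$ is
smooth up to the edge. In the same way, the quotient on the right of
\eqref{e:change} tends to $-\overline{D_u\beta}$. Hence
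$\int_MD_u(\omega\wedge\bar\beta)=0$, and Lemma~\ref{l:tangent} applies.

If $M$ is not orientable, extend its orientation bundle to a flat line
bundle on a tubular neighbourhood. Let $\chi(Z,\bar Z)$ be a real-analytic
section of the complexified bundle; such sections are dense among the
smooth ones. Put $\Theta=\chi\,dZ_I\wedge d\bar Z_J$, where $|I|=n+d$ and
$|J|=n$. The polarization $\chi(Z,\bar W)$ is defined near the diagonal of
$M\times M$, and for large $j$ we have
\[
\int_M\chi(f_j,\bar Z)\,f_j^*dZ_I\wedge d\bar Z_J
=\int_M\chi(Z,\bar g_j)\,dZ_I\wedge\overline{g_j^*dZ_J}.
\]
Subtract $\int_M\Theta$ and divide by $\eps_j$. Localize by a fine
partition of unity, and expand $\chi$ in a power series in the argument
that does not depend on $j$. Each term converges as in \eqref{e:quot}, and
Cauchy's estimates give a summable majorant. We obtain
$\int_MD_u\Theta=0$, and conclude as in Lemma~\ref{l:tangent}.
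\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:criterion}}]
Let $\g$ be the space of smooth real vector fields $V$ on $M$ such that
$VZ$ is CR. A uniform limit of maps $VZ$ with $V\in\g$ is a weak
infinitesimal automorphism, and is therefore smooth. So $\g$ is complete in
both the $\cC^0$ and the $\cC^1$ norm. The two norms are then equivalent,
and $\dim\g<\infty$ by the Arzel\`a--Ascoli theorem. Choose a bounded
real-linear map $\Lambda\colon\mathcal E\to\g$ with
$\Lambda\mathcal R(VZ)=V$ for all $V\in\g$.

Let $f_j\to\id$ in $\cC^r$. The continuous maps
\[
\g\to\g,\qquad V\mapsto\Lambda\mathcal R(Z\circ\exp V\circ f_j-Z),
\]
converge uniformly on bounded sets to a map of the form $V+o(|V|)$. By
Brouwer's theorem, for large $j$ they have zeros $V_j$ with $V_j\to0$. The
automorphisms $f_j'=\exp V_j\circ f_j$ tend to $\id$ in $\cC^r$ and satisfy
$\Lambda\mathcal R(Z\circ f_j'-Z)=0$.

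Suppose that $f_j'\ne\id$ for infinitely many $j$.
Proposition~\ref{p:quotients} then gives a nonzero weak infinitesimal
automorphism. By hypothesis it equals $VZ$ for some $V\in\g$, and by
construction $V=\Lambda\mathcal R(VZ)=0$. This is a contradiction.

Thus $f_j=\exp(-V_j)$ for large $j$, and $f_j\to\id$ in $\cC^\infty$. Both
topologies are metrizable group topologies, so they agree. We have also
shown that the image under $\exp$ of the closed unit ball of $\g$ is a
neighbourhood of $\id$. Hence $\AutCR(M)$ is locally compact. By the
theorem of Bochner and Montgomery \cite{BM,MZ}, a locally compact group
acting continuously and effectively by smooth diffeomorphisms on a compact
manifold is a Lie group, and its action is smooth.
\end{proof}

\section{Regularity of infinitesimal automorphisms and CR
diffeomorphisms}\label{s:reg}

The second ingredient of Theorem~\ref{t:main} is the following.

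\begin{Thm}\label{t:reg}
Let $M\subset\C^N$ be a smooth compact CR submanifold.
\begin{enumerate}
\item[(a)] Every weak infinitesimal automorphism $u$ of $M$ is smooth.
\item[(b)] If $M$ has the wedge extension property, then every CR
diffeomorphism $f$ of class $\cC^1$ from $M$ onto a smooth CR submanifold
$M'\subset\C^N$ is smooth.
\end{enumerate}
\end{Thm}

Under a pointwise nondegeneracy assumption, a local version of (a) was
proved by F\"urd\"os and Lamel \cite{FL}.

We treat the two parts together. In case (a) put $M'=M$ and $F=\id$. In
case (b) put $u=F=f$. In both cases $u$ is a $\C^N$-valued CR distribution
on $M$, and $F\colon M\to M'$ is a CR diffeomorphism of class $\cC^1$.

Fix $x_0\in M$ and put $p'=F(x_0)$. After permuting the coordinates,
$T^{1,0}M'$ has near $p'$ a smooth frame
\[
L_i=\sum_{\mu=1}^Nc_{i\mu}\frac{\partial}{\partial Z_\mu}
\quad(1\le i\le n),\qquad c_{i\mu}=\delta_{i\mu}\ \text{ for }\mu\le n .
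\]
The Levi form of $M'$ is represented by the tangent vector fields
\begin{equation}\label{e:T}
T_{ik}=[L_i,\bar L_k]=\sum_{\mu>n}\Big((L_i\bar c_{k\mu})
\frac{\partial}{\partial\bar Z_\mu}
-(\bar L_kc_{i\mu})\frac{\partial}{\partial Z_\mu}\Big).
\end{equation}
For $a\in\C^N$ put $\pi a=\sum_{i\le n}a_iL_i$, regarded as a vector in
$\C^N$. Define a smooth matrix function $A$ on $M'$ near $p'$ by
\[
Aa=\Big(a-\pi a,\ \sum_{i\le n}a_iT_{i1},\ \dots,\
\sum_{i\le n}a_iT_{in}\Big).
\]
Its kernel at each point is the kernel of the Levi form. The rank of $A$ is
in general not constant.

Choose a wedge $\W$ at $x_0$ from which $u$ is a boundary value, and a
vector $\nu$ in its cone $\Gamma$. We use $x=(z,\re w)$ as coordinates on
$M$, identify $\nu$ with $(0,\nu)$, and write $\xi$ for the variable dual
to $x$. The $\cC^\infty$ wavefront set is denoted by $\WF$.

\begin{Lem}\label{l:wf}
{\rm(i)} If $h$ is a boundary value from $\W$, then $\xi\cdot\nu>0$ on
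$\WF(h)$ near $x_0$.

{\rm(ii)} Let $P$ and $Q$ be polynomials, with smooth coefficients, in
finitely many continuous boundary values from $\W$. If $Q(x_0)\ne0$, then
$\xi\cdot\nu\ge0$ on $\WF(P/Q)$ near $x_0$.
\end{Lem}

\begin{proof}
Consider functions $H(x,y)$ defined for $x$ near $x_0$ and small $y>0$.
Call $H$ almost analytic if it grows at most like a power of $1/y$ and
$(\nu\cdot\partial_x+i\partial_y)H=O(y^K)$ for every $K$. The boundary
value of such a function has wavefront set in $\{\xi\cdot\nu\ge0\}$, see
\cite[Chapter V]{BCH}. By Borel's lemma, every smooth function of $x$ has a
smooth almost analytic extension. If $\tilde\zeta$ is one for $\zeta$, then
$\tilde\zeta(x,y)$ lies in $\W$ at a distance comparable to $y$ from
$\partial\W$. So $\hat h\circ\tilde\zeta$ is an almost analytic extension
of $h$.

If $(x_0,\xi)\in\WF(h)$, it follows that $\xi\cdot\nu'\ge0$ for every
$\nu'\in\Gamma$. Since $h$ is CR, the $z$-components of $\xi$ vanish. As
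$\Gamma$ is open, $\xi\cdot\nu>0$. This persists near $x_0$ because
$\WF(h)$ is closed, which proves (i).

In (ii), all the extensions are continuous up to $y=0$ by (B2).
Substituting them in $P/Q$ gives a bounded almost analytic extension of
$P/Q$.
\end{proof}

We can now derive the reflection identities. The second one is a microlocal
form of Webster's idea of reflecting the complex tangent space along with
the map \cite{We,NWY}.

\begin{Pro}\label{p:reflect}
In case {\rm(a)}, $Au$ is smooth near $x_0$. In case {\rm(b)}, there are
finitely many functions $\psi\in\cC_c^\infty(\C^N)$ such that
$\xi\cdot\nu\le0$ on $\WF(\psi\circ f)$ near $x_0$, and
\begin{equation}\label{e:dominate}
|Aa|\le C\sum_\psi|\partial\psi\cdot a|,\qquad a\in\C^N,
\end{equation}
on a neighbourhood of $p'$ in $M'$.
\end{Pro}

\begin{proof}
Let $\rho_l$ be real local defining functions of $M'$. The common kernel of
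the forms $\partial\rho_l$ is $T^{1,0}M'$, which has constant rank. So the
components of $a-\pi a$ are combinations of the $\partial\rho_l\cdot a$
with smooth coefficients.

In case (a), $\partial\rho_l\cdot u=-\overline{\partial\rho_l\cdot u}$. By
Lemma~\ref{l:wf}(i), the two sides have disjoint wavefront sets near $x_0$,
so they are smooth. Hence $u_\mu-\sum_iu_ic_{i\mu}$ is smooth for every
$\mu$. Applying $\bar L_k$, we find that $\sum_iu_i\bar L_kc_{i\mu}$ is
smooth. By \eqref{e:T}, the tangent field $\sum_iu_iT_{ik}$ therefore has
smooth pairings with $dZ_1,\dots,dZ_N$, and it is annihilated by
$d\bar Z_1,\dots,d\bar Z_n$. These forms span $\C T^*M'$, so the field is
smooth.

In case (b), take for the functions $\psi$ the $\rho_l$ and smooth
extensions of the $\bar c_{k\mu}$, cut off away from $p'$. The forms
$dZ_1,\dots,dZ_n,d\bar Z_1,\dots,d\bar Z_N$ also span $\C T^*M'$. The
first $n$ of them annihilate $T_{ik}$, and
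\[
d\bar Z_\mu\Big(\sum_ia_iT_{ik}\Big)=\partial\bar c_{k\mu}\cdot\pi a
=\partial\bar c_{k\mu}\cdot a+O(|a-\pi a|).
\]
This proves \eqref{e:dominate}. Clearly $\rho_l\circ f=0$. Let
$X_1,\dots,X_n$ be a smooth frame of $T^{1,0}M$ near $x_0$. Since $f$ is a
CR diffeomorphism, the matrix $(X_kf_i)_{i,k\le n}$ is invertible and
\[
X_kf_\mu=\sum_{i\le n}(X_kf_i)\,(c_{i\mu}\circ f).
\]
By (B2), each $X_kf_\mu$ is a combination, with smooth coefficients, of the
continuous boundary values of the functions
$\partial\hat f_\mu/\partial\zeta_l$. Cramer's rule and
Lemma~\ref{l:wf}(ii) give $\xi\cdot\nu\ge0$ on $\WF(c_{i\mu}\circ f)$ near
$x_0$. Complex conjugation reverses the sign.
\end{proof}

\section{Proof of Theorem~\ref{t:reg}}\label{s:proof}

We keep the notation of Section~\ref{s:reg}. The point $x_0$ is arbitrary
until Section~\ref{ss:end}.

\subsection{A weighted estimate}

We begin with the integration by parts of H\"ormander and Kohn
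\cite{Ho,Ko}, with the sign of the weight reversed. The Levi form enters
only through $Aa$, so no pseudoconvexity is needed.

\begin{Lem}\label{l:weight}
Let $\Psi'$ be a smooth strictly plurisubharmonic function on $\C^N$, and
put $\Psi=\Psi'\circ F$. There are constants $C,t_0$ and a neighbourhood
$U_0$ of $x_0$ such that
\[
t\int_M|a|^2e^{t\Psi}\le C\int_M\Big(|\bar\partial_ba|^2
+|(A\circ F)a|\,\big(|da|+t|a|\big)\Big)e^{t\Psi}
\]
for all $t\ge t_0$ and all $a\in\cC_c^1(U_0,\C^N)$.
\end{Lem}

\begin{proof}
Transport by the $\cC^1$ CR diffeomorphism $F$ changes each term by a
bounded factor. So we may work on $M'$, and by approximation we may assume
that $a$ is smooth.

Use the inner product with weight $e^{t\Psi'}$. The adjoint of $\bar L_i$
is $-L_i^t$, where $L_i^t=L_i+tL_i\Psi'+\operatorname{div}L_i$. Summing
over $i,k\le n$, we have
\[
0\le\Big\|\sum_iL_i^ta_i\Big\|^2
=\sum_{i,k}\langle\bar L_ka_i,\bar L_ia_k\rangle
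-\sum_{i,k}\langle[\bar L_k,L_i^t]a_i,a_k\rangle .
\]
Let $H_{ik}$ be the complex Hessian of $\Psi'$ evaluated on $L_i$ and
$\bar L_k$. By \eqref{e:T},
\[
[\bar L_k,L_i^t]=tH_{ik}-T_{ik}-t\,\partial\Psi'(T_{ik})
+\bar L_k(\operatorname{div}L_i).
\]
The matrix $(H_{ik})$ is positive definite. Since
$\overline{T_{ik}}=-T_{ki}$, we have $|\sum_k\bar a_kT_{ik}|\le|Aa|$.
Therefore
\[
t\sum_{i\le n}\|a_i\|^2\le C\int_{M'}\Big(|\bar\partial_ba|^2+|a|^2
+|Aa|\,\big(|da|+t|a|\big)\Big)e^{t\Psi'} .
\]
Finally $|a|^2\le C\sum_{i\le n}|a_i|^2+C|Aa||a|$, and the term $|a|^2$ on
the right is absorbed for large $t$.
\end{proof}

\subsection{Dyadic estimates}

We work in the coordinates $x\in\R^m$, where $m=\dim M$. Let $\Delta_j$,
$j\ge0$, be a Littlewood--Paley decomposition, where for $j\ge1$ the
multiplier of $\Delta_j$ is supported in $2^{j-1}\le|\xi|\le2^{j+1}$.
Choose smooth cutoff functions $\chi$ and $\chi_0$ with small supports,
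such that $\chi=1$ near $x_0$ and $\chi_0=1$ near $\supp\chi$. Put
$v=\chi_0u$.

Fix an integer $K>m+2$ and a number $\kappa\ge0$, with $\kappa=0$ in case
(b). Choose an integer $j_0\ge2$ with $2^{j_0}>2K$. For $j>j_0$ put
\[
\Phi_j(x)=\frac{2^{jm}}{(1+2^j|x|)^{K}},\qquad
R_j=2^{-Kj}+\sum_{l\ge j-j_0}2^{-\kappa(l-j)}\,\Phi_j*|\Delta_lv| .
\]
We call a sequence {\em negligible} if it is $O(2^{-Lj})$ for every $L$.

\begin{Lem}\label{l:dyadic}
If $\supp\chi_0$ is small enough, then on $\supp\chi$ we have
\[
|\Delta_jv|+|\bar\partial_b\Delta_jv|+2^{-j}|d\Delta_jv|
+2^j|(A\circ F)\Delta_jv|\le CR_j ,
\]
with $C$ independent of $j$.
\end{Lem}

\begin{proof}
Put $\tilde\Delta_j=\sum_{|l-j|\le2}\Delta_l$. The bounds for $\Delta_jv$
and $d\Delta_jv$ follow from $\Delta_j=\Delta_j\tilde\Delta_j$.

Let $c\in\cC_c^\infty(\R^m)$, and let $h$ be a compactly supported
distribution. The sequence $[c,\Delta_j](h-\tilde\Delta_jh)$ is uniformly
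negligible, because the Fourier transform of $c$ decays rapidly. The kernel
of $[c,\Delta_j]$ is bounded by $C2^{-j}\Phi_j(x-y)$. Hence
\begin{equation}\label{e:commutator}
|[c,\Delta_j]h|\le C2^{-j}\big(\Phi_j*|\tilde\Delta_jh|+2^{-Kj}\big).
\end{equation}
Apply this with $c$ a coefficient of a $(0,1)$ vector field $\bar X$, and
with $h$ a first derivative of $v$. Since
$|\tilde\Delta_j\partial_xv|\le C2^j\Phi_j*|\tilde\Delta_jv|$ and
$\Phi_j*\Phi_j\le C\Phi_j$, we get $|[\bar X,\Delta_j]v|\le CR_j$. As
$\bar Xv=0$ near $\supp\chi$, the sequence $\Delta_j\bar Xv$ is negligible
on $\supp\chi$. This proves the bound for $\bar\partial_b\Delta_jv$.

In case (a), $Av$ is smooth by Proposition~\ref{p:reflect}, and the last
bound also follows from \eqref{e:commutator}.

In case (b) we use a pointwise form of Bony's paralinearization \cite{Bo}.
By Lemma~\ref{l:wf}(i), the Fourier transform of $v$ decays rapidly outside
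a closed cone on which $\xi\cdot\nu>0$ for $\xi\ne0$. Choose a smooth
multiplier, homogeneous of degree zero, which equals one near this cone and
is supported in $\{\xi\cdot\nu>0\}$. Let $\Delta_j^+$ be its composition
with $\Delta_j$. Let $\psi$ be one of the functions of
Proposition~\ref{p:reflect}. Then the three sequences
\[
\Delta_j^+v-\Delta_jv,\qquad\Delta_j^+\bar v,\qquad\Delta_j^+(\psi\circ v)
\]
are negligible on $\supp\chi$. By \eqref{e:dominate}, it is enough to show
that
\begin{equation}\label{e:para}
\big|\Delta_j^+(\psi\circ v)-\partial\psi(v)\cdot\Delta_j^+v
-\bar\partial\psi(v)\cdot\Delta_j^+\bar v\big|\le C2^{-j}R_j .
\end{equation}

Write $v=v_0+v_1$, where $v_1=\sum_{l\ge j-j_0}\Delta_lv$. Since $v$ is
Lipschitz, $|v_1|\le C2^{-j}$. Fix $x$ and put
$\ell(y)=2^{-j}(1+2^j|x-y|)$. Then both $v(y)$ and $v_0(y)$ are within
$C\ell(y)$ of $v(x)$. If $P$ is the Taylor polynomial of degree $K$ of
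$\psi$ at $v(x)$, it follows that
\[
\psi(v(y))=P(v_0(y))+d\psi(v(x))\,v_1(y)
+O\big(\ell(y)^{K+1}+\ell(y)|v_1(y)|\big).
\]
The spectrum of $P\circ v_0$ lies in $|\xi|\le K2^{j-j_0}<2^{j-1}$, so
$\Delta_j^+$ annihilates it. Moreover $\Delta_j^+v_1=\Delta_j^+v$ and
$\Delta_j^+\bar v_1=\Delta_j^+\bar v$. Apply $\Delta_j^+$ and evaluate at
$x$. The error term contributes at most
$C2^{-j}(2^{-Kj}+\Phi_j*|v_1|(x))$. Since $\kappa=0$, this proves
\eqref{e:para}.
\end{proof}

\subsection{Completion of the proof}\label{ss:end}

We shall use Lemma~\ref{l:weight} with $t$ proportional to the logarithm of
the frequency. This amounts to working in a Sobolev space of variable
order, a device familiar from the study of hypoellipticity \cite{Mo}.

Suppose that $u$ is not smooth. Its local Sobolev exponent
\[
s(x)=\sup\{r: u\in H^r\text{ near }x\}\in(-\infty,+\infty]
\]
is lower semicontinuous and not identically $+\infty$. Since $M$ is
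compact, $s-|F|^2$ attains a finite minimum. Let $x_0$ be a point where it
does, put $s_0=s(x_0)$, and define
\[
\Psi'(Z)=s_0+|Z|^2-|p'|^2-\tfrac12|Z-p'|^2 .
\]
This function is strictly plurisubharmonic, and $\Psi=\Psi'\circ F$
satisfies
\begin{equation}\label{e:touch}
\Psi(x_0)=s_0,\qquad s(x)\ge\Psi(x)+\tfrac12|F(x)-p'|^2 .
\end{equation}
Take $\supp\chi_0\subset U_0$ so small that Lemma~\ref{l:dyadic} holds and
$|\Psi-s_0|<1/2$ on it. Modifying $\Psi$ outside a neighbourhood of
$\supp\chi_0$, we regard it as a Lipschitz function on $\R^m$ with
$|\Psi-s_0|\le1/2$. Take $K\ge s_0+2$ and $\kappa=\max(0,1-s_0)$, so that
$\kappa+\Psi\ge1/2$. In case (b) we have $s_0\ge1$, so $\kappa=0$ as
required. Put
\[
e_j=\|2^{j\Psi}\Delta_jv\|_{L^2(\R^m)} .
\]

If $x\in\supp\chi_0$ and $r<s(x)$, then the $L^2$ norm of $\Delta_jv$ on
some neighbourhood of $x$ is $O(2^{-rj})$. Outside any neighbourhood of
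$\supp\chi_0$, its $L^2$ norm is negligible. Since $F$ is injective,
\eqref{e:touch} and a finite covering give
\begin{gather}
e_j=O(2^{j/4}),\label{e:apriori}\\
\|(1-\chi)2^{j\Psi}\Delta_jv\|_{L^2}=O(2^{-\sigma j})
\quad\text{for some }\sigma\in(0,1).\label{e:outside}
\end{gather}

Apply Lemma~\ref{l:weight} to $a=\chi\Delta_jv$ with $t=2j\log2$. By
Lemma~\ref{l:dyadic}, the expression in parentheses on its right-hand side
is at most $CR_j^2$. So for large $j$,
\begin{equation}\label{e:gain}
\|\chi2^{j\Psi}\Delta_jv\|_{L^2}
\le Cj^{-1/2}\,\|2^{j\Psi}R_j\|_{L^2(\supp\chi)} .
\end{equation}
Considering separately the cases $|x-y|\le2^{-j/2}$ and $|x-y|>2^{-j/2}$,
we see that
\[
2^{j(\Psi(x)-\Psi(y))}\le C(1+2^j|x-y|)^2 .
\]
Since $K>m+2$, Young's inequality gives, for $l\ge j-j_0$,
\[
2^{-\kappa(l-j)}\big\|2^{j\Psi}(\Phi_j*|\Delta_lv|)\big\|_{L^2}
\le C2^{-\kappa(l-j)}\|2^{j\Psi}\Delta_lv\|_{L^2}
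\le C2^{-(l-j)/2}e_l .
\]
Combining this with \eqref{e:outside} and \eqref{e:gain}, we obtain
\begin{equation}\label{e:recursion}
e_j\le Cj^{-1/2}\sum_{l\ge j-j_0}2^{-(l-j)/2}e_l+C2^{-\sigma j} .
\end{equation}
The numbers $E_j=\sup_{l\ge j}2^{-(l-j)/4}e_l$ are finite by
\eqref{e:apriori}, and \eqref{e:recursion} implies
\[
E_j\le Cj^{-1/2}E_{j-j_0}+C2^{-\sigma j} .
\]
For large $j$ it follows that
$2^{\sigma j}E_j\le\frac12\,2^{\sigma(j-j_0)}E_{j-j_0}+C$. Hence
$e_j\le E_j=O(2^{-\sigma j})$.

Near $x_0$ we have $\Psi\ge s_0-\sigma/2$, so the $L^2$ norm of $\Delta_jv$
there is $O(2^{-(s_0+\sigma/2)j})$. Therefore $s(x_0)\ge s_0+\sigma/2$.
This contradiction proves Theorem~\ref{t:reg}.\qed

\section{Proof of Theorem~\ref{t:main}}\label{s:final}

It remains to verify the condition of Definition~\ref{d:E}.

\begin{Lem}\label{l:E}
Let $M$ be as in Theorem~{\rm\ref{t:main}}. Then $M$ satisfies $(E_1)$.
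Under either assumption of Theorem~{\rm\ref{t:main}(ii)}, it satisfies
$(E_0)$.
\end{Lem}

\begin{proof}
Let $\W$ be a wedge at $p$ to which all functions in $\CR(M)$ extend, and
let $\W'$ be a strictly smaller one. By (B2) and the closed graph theorem,
$\sup_{\W'}|d\hat h|\le C\|h\|_{\cC^1}$ for all CR functions $h$ of class
$\cC^1$. At a point $\zeta(x)+(0,iy)$ of $\W'$, with $x$ in the edge, we
therefore have
\[
\hat f\big(\zeta(x)+(0,iy)\big)
=\zeta(f(x))+(0,iy)+O\big(\|f-\id\|_{\cC^1}|y|\big).
\]
So $\hat f(\W')\subset\W$ when $f$ is $\cC^1$ close to $\id$. The two sides
of \eqref{e:compat} are then holomorphic on $\W'$ with the same boundary
value, and $(E_1)$ follows.

Suppose that $M$ is minimal at $p$. By the Baouendi--Treves theorem
\cite{BT}, there is a neighbourhood $U$ of $p$ on which each $h\in\CR(M)$
is a uniform limit of polynomials $P_k(\zeta)$. Choose a neighbourhood
$U'\Subset U$ of $p$. By Tumanov's theorem \cite{Tu}, all continuous CR
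functions on $U'$ extend to a fixed wedge $\W$ at $p$. As in
Section~\ref{s:criterion}, the extension does not increase the supremum
norm. Hence $P_k\to\hat h$ on $\W$. If $f(U')\subset U$, then for the same
reason $P_k\circ\hat f\to\widehat{h\circ f}$ on $\W$. This gives
\eqref{e:compat} on any ball $B\Subset\W$, for all $f$ that are uniformly
close to $\id$.

Finally, let $M$ be a hypersurface in a connected Stein manifold
$X\subset\C^N$ with $\dim X\ge2$. Automorphisms close to $\id$ preserve
each component of $M$, so we may assume that $M$ is connected. Then $M$
bounds a domain $D\Subset X$, and $X\setminus\overline D$ is connected and
unbounded. By the Hartogs--Bochner theorem, each $h\in\CR(M)$ has a
continuous extension $\hat h$ to $\overline D$ which is holomorphic in $D$
(see \cite{HL,MP}).

So $f\in\AutCR(M)$ extends to a map $\tilde f\colon\overline D\to X$. Its
fibres over $X\setminus\overline D$ are compact analytic subsets of $D$,
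hence finite. The number of their points, counted with multiplicity, is the
topological degree of $\tilde f$ over $X\setminus\overline D$, which is
zero. Thus $\tilde f(D)\subset\overline D$. If $f$ is uniformly close to
$\id$, then so is $\tilde f$, and its Jacobian does not vanish identically.
Outside the zero set of the Jacobian, $\tilde f$ is open and takes values
in $D$. By Riemann's extension theorem, the continuous function
$\hat h\circ\tilde f$ is holomorphic in $D$. It is therefore the extension
of $h\circ f$, which gives $(E_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:main}}]
Parts (i) and (ii) follow from Theorem~\ref{t:criterion},
Theorem~\ref{t:reg}(a) and Lemma~\ref{l:E}. Part (iii) is
Theorem~\ref{t:reg}(b), once both Stein manifolds are embedded in the same
$\C^N$.
\end{proof}

Corollaries~\ref{c:hyp} and \ref{c:min} follow, since the manifolds in them
have the wedge extension property.

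\section{Proof of Theorem~\ref{t:domain}}\label{s:domain}

Embed the Stein manifold in $\C^N$, let $n+1$ be its dimension, and put
$M=\partial D$. By Cartan's theorem \cite{Ca,Kob}, $\Aut(D)$ is a Lie group
acting smoothly on $D$. Let $(\phi_t)$ be a one-parameter subgroup, let $V$
be its generator, and put $\hat u=VZ$. This is a holomorphic map from $D$
to $\C^N$.

Apply Lemma~\ref{l:iterate} with $\Omega=D$, $\cH=H^\infty(D)$,
$Uh=h\circ\phi_t$ and $\eps=C|t|$. It shows that the maps
$(Z\circ\phi_t-Z)/t$ are uniformly tempered for small $t\ne0$. Their limit
$\hat u$ is therefore tempered, and has a boundary value $u$ on $M$.

Let $\omega$ and $\beta$ be holomorphic polynomial forms of degrees $n+1$
and $n$. Automorphisms of $D$ preserve the $L^2$ norm of holomorphic forms
of top degree. So both sides of the identity
\[
\int_D\phi_t^*\omega\wedge\overline{d\beta}
=\int_D\omega\wedge\overline{\phi_{-t}^*\,d\beta}
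\]
converge absolutely. Apply Stokes' theorem on $\{\delta>y\}$ and let
$y\to0$. We get
\[
\int_M\phi_t^*\omega\wedge\bar\beta
=\int_M\omega\wedge\overline{\phi_{-t}^*\beta},
\]
where the tempered holomorphic forms $\phi_t^*\omega$ and
$\phi_{-t}^*\beta$ stand for their boundary values. Subtract
$\int_M\omega\wedge\bar\beta$, divide by $t$, and pass to the limit as in
\eqref{e:change}. The result is $\int_MD_u(\omega\wedge\bar\beta)=0$.

By Lemma~\ref{l:tangent}, $u$ is a weak infinitesimal automorphism of $M$,
and by Theorem~\ref{t:reg}(a) it is smooth. By (B2) and \eqref{e:tangent},
$V$ extends to a smooth vector field on $\overline D$ tangent to $M$. Hence
$(t,q)\mapsto\phi_t(q)$ extends smoothly to $\R\times\overline D$.

If $V_1,\dots,V_k$ is a basis of the Lie algebra of $\Aut(D)$, the products
$\exp(t_1V_1)\cdots\exp(t_kV_k)$ give a chart at the identity. In this
chart the action is smooth on $\overline D$. Since the chart generates
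$\Aut(D)^0$, the theorem follows.\qed

\end{document}
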